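\documentclass[12pt]{amsart}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\HD}{HD}
\DeclareMathOperator{\hyp}{hyp}
\numberwithin{equation}{section}

\begin{document}

\title[A Nonlinear Alt--Caffarelli--Friedman Theorem]{Flat Points of Disjoint Subsolutions and an Alt--Caffarelli--Friedman Theorem for Nonlinear Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

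\begin{abstract} We extend the growth estimate of Alt, Caffarelli and Friedman, together with its case of equality, to the $p$-Laplacian and to homogeneous, rotation invariant, fully nonlinear elliptic operators, in every dimension. The two phases may have different exponents. At each point, either a weighted product of their slopes tends to zero, or it has a positive limit and both phases become flat. As an application, we prove Lipschitz regularity in nonlinear two-phase free boundary problems, including the transmission problem for the $(p,q)$-Laplacian.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about how fast two subsolutions of a nonlinear elliptic equation can grow away from a common zero when they are positive on disjoint sets. For the Laplacian, the answer is contained in the monotonicity formula of Alt, Caffarelli and Friedman \cite{ACF}, which rests on an eigenvalue inequality of Friedland and Hayman \cite{FH}. The formula is mostly used through the following consequences (for the second, see \cite{AKN}).
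\begin{quotation}\noindent Let $u_1,u_2\geq 0$ be continuous subharmonic functions with $u_1u_2=0$. Then
\[ r^{-2}\sup_{B(x,r)}u_1\,\sup_{B(x,r)}u_2 \]
stays bounded as $r\to0$. If it does not tend to zero, then every blow-up of $(u_1,u_2)$ at $x$, with the two functions normalized separately, consists of the positive and negative parts of a linear function.\end{quotation}
These facts give Lipschitz regularity in two-phase free boundary problems \cite{ACF,Caf}. They are also basic in the study of harmonic measure from two sides \cite{KPT,AMTV}.

The lack of a counterpart for the $p$-Laplacian and for fully nonlinear equations is a long-standing obstacle in free boundary theory, and it has been circumvented only in particular problems. Lewis and Nystr\"om \cite{LN} treat $p$-harmonic free boundaries that are assumed to be close to a Lipschitz graph. Dipierro and Karakhanyan proved Lipschitz regularity for minimizers of the two-phase $p$-Bernoulli functional \cite{DK1}, and found a discrete monotonicity formula for minimizers in the plane when $p$ is near 2 \cite{DK2}. Wang \cite{W} constructed Lipschitz solutions for concave operators. De Silva and Savin proved Lipschitz regularity for fully nonlinear problems whose free boundary condition is asymptotically linear \cite{DS1}, and classified global Lipschitz solutions \cite{DS2}. With Caffarelli they treated general conditions in the plane \cite{CDS}. For minimizers of
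\begin{equation}\label{pq} \int |\nabla u^+|^p+|\nabla u^-|^q,\qquad p\neq q,\end{equation}
Colombo, Kim and Shahgholian \cite{CKS} proved H\"older continuity, and Kim and Shahgholian \cite{KS} obtained H\"older exponents near one when $|p-q|$ is small. To our knowledge, the quoted statement has remained open for every $p\neq2$ in dimensions $n\geq3$, and so has the Lipschitz regularity of minimizers of \eqref{pq}. We prove both below.

The following notation covers all of our operators at once. Let $n\geq2$, and let $\Phi$ be a function of symmetric $n\times n$ matrices such that, for some $0<\lambda\leq\Lambda$,
\begin{equation}\label{Phi}\begin{gathered}
\lambda\tr N\leq\Phi(A+N)-\Phi(A)\leq\Lambda\tr N,\\
\Phi(tA)=t\Phi(A),\qquad \Phi(OAO^T)=\Phi(A)
\end{gathered}\end{equation}
whenever $N\geq0$, $t\geq0$ and $O$ is orthogonal. No convexity is assumed. Put $\Phi_1=\Phi$ and $\Phi_2(A)=-\Phi(-A)$. Fix \emph{weights} $a_1,a_2>0$, and write $s=a_1+a_2$. For $\xi\neq0$ and $i=1,2$, define
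\begin{equation}\label{Fi}
F_i(\xi,A)=\Phi_i\big(T_i(\xi)AT_i(\xi)\big),\qquad T_i(\xi)=I+(a_i-1)\frac{\xi\otimes\xi}{|\xi|^2}.
\end{equation}
A \emph{pair} in an open set $U\subset\RR^n$ consists of upper semicontinuous functions $u_1,u_2:U\to[0,\infty)$ such that $u_1u_2=0$ and each $u_i$ is a subsolution of $F_i$ where it is positive. By this we mean that $F_i(\nabla\varphi(x),D^2\varphi(x))\geq0$ whenever a $C^2$ function $\varphi$ touches $u_i$ from above at a point $x$ with $u_i(x)>0$ and $\nabla\varphi(x)\neq0$. No free boundary condition is imposed.

\begin{example}\label{exP} Let $1<p_1,p_2<\infty$, $\Phi=\tr$ and $a_i=\sqrt{p_i-1}$. Then $F_i(\nabla\varphi,D^2\varphi)=|\nabla\varphi|^{2-p_i}\Delta_{p_i}\varphi$. So a nonnegative $p_1$-subharmonic function and a nonnegative $p_2$-subharmonic function with product zero form a pair (see \cite{JLM}).\end{example}

\begin{example}\label{exF} Let $a_1=a_2=1$. If $u$ is continuous and $\Phi(D^2u)=0$ in $\{u\neq0\}$ in the viscosity sense, then $(u^+,u^-)$ is a pair. For instance, $\Phi$ may be either of the Pucci operators.\end{example}

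Balls $B(x,r)$ and $B_r=B(0,r)$ are closed. For $B(x,r)\subset U$, put
\[ S_i(x,r)=\max_{B(x,r)}u_i,\qquad J(x,r)=\Big(\frac{S_1(x,r)}{r}\Big)^{a_1}\Big(\frac{S_2(x,r)}{r}\Big)^{a_2}.\]
For $v\geq0$, let $\hyp v=\{(y,t):y\in B_1,\ 0\leq t\leq v(y)\}$. For a unit vector $e$, let $\ell_1^e(y)=(y\cdot e)^+$ and $\ell_2^e(y)=(y\cdot e)^-$. When $J(x,r)>0$, the \emph{local flatness} of the pair is
\[ \theta(x,r)=\min_{|e|=1}\ \max_{i=1,2}\ \HD\Big[\hyp\frac{u_i(x+r\,\cdot)}{S_i(x,r)},\ \hyp\ell_i^e\Big],\]
where $\HD$ is the Hausdorff distance. Unless we say otherwise, positive constants $c$ and $C$ depend only on $n,\lambda,\Lambda,a_1,a_2$.

\begin{theorem}\label{growth} If $(u_1,u_2)$ is a pair in $U$ and $B(x,r)\subset U$, then
\[ J(x,t)\leq C\,J(x,r)\quad\text{for all }0<t\leq r.\]\end{theorem}

\begin{theorem}\label{structure} Let $(u_1,u_2)$ be a pair in $U$.
\begin{enumerate}
\item The limit $J(x,0)=\lim_{r\to0}J(x,r)$ exists at every $x\in U$. It is finite and upper semicontinuous in $x$.
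\item If $J(x,0)>0$, then $\lim_{r\to0}\theta(x,r)=0$.
\item The set $\Gamma=\{x:J(x,0)>0\}$ has Hausdorff dimension at most $n-1$.
\end{enumerate}\end{theorem}

In particular, we obtain a nonlinear Friedland--Hayman inequality.

\begin{corollary}\label{FHcor} Let $(u_1,u_2)$ be a pair in $\RR^n$ such that $u_i\not\equiv0$ is homogeneous of degree $\alpha_i>0$. Then
\[ a_1(\alpha_1-1)+a_2(\alpha_2-1)\geq0.\]
Equality holds only if $u_1$ and $u_2$ are multiples of $\ell_1^e$ and $\ell_2^e$ for some $e$.\end{corollary}

The weights $\sqrt{p_i-1}$ in Example \ref{exP} are forced. The positive homogeneous $p$-harmonic function that vanishes on the sides of a planar sector of opening $\pi+t$ is known explicitly \cite{Ar}, and its degree is $1-t/(\pi\sqrt{p-1})+O(t^2)$. Complementary sectors, with $t$ small and of either sign, show that Theorem \ref{growth} fails for every other ratio of the exponents in $J$. Some compatibility between the operators is needed as well, since the Friedland--Hayman inequality can fail for two different linear operators \cite{CDS,ST}.

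The plan for Theorem \ref{structure} comes from Badger's work \cite{B} on zero sets of harmonic polynomials. For the pair $(h^+,h^-)$ given by such a polynomial, $\Gamma$ is the set of flat points studied there. Badger measures the linear part of $h$ by a quantity built from supremum norms, whose behavior under a change of scale is elementary. He then uses normal families to turn the rigidity of model solutions into a uniform alternative, so that a test at one scale controls flatness at all smaller scales. That method suits the present problem because it needs no integral monotonicity formula.

Subsolutions have no Taylor expansion, so we need a different measure of the linear part. We use the supremum of $u_1(x_1)^{a_1}u_2(x_2)^{a_2}/|x_1-x_2|^{s}$ over a ball. It is obviously monotone in the radius. The main point is that it obeys a maximum principle, because of an exact cancellation at the exponent $s$; see \eqref{square}. Doubling the variables to prove regularity is due to Ishii and Lions \cite{IL}. The directions in which we differentiate are a weighted form of the reflection coupling of Lindvall and Rogers \cite{LR}, which also underlies the sharp two-point estimates of Andrews and Clutterbuck \cite{AC}.

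The paper has two parts. In the first, \S\S\ref{SectSize}--\ref{SectFlat}, we study arbitrary pairs. Section \ref{SectSize} contains the maximum principle and the proof of Theorem \ref{growth}. In \S\ref{SectBlowups} we discuss limits of pairs and identify the extremal ones. In \S\ref{SectFlat} we show that at each scale either the pair is flat or our monotone quantity drops by a definite factor, and we deduce Theorem \ref{structure}. The second part, \S\ref{SectFB}, gives Lipschitz estimates for viscosity solutions with general free boundary conditions (Theorem \ref{viscthm}) and for minimizers with any number of phases and arbitrary exponents (Theorem \ref{minthm}). It also lists some open problems.

\section{Relative Size of Two Phases}\label{SectSize}

\begin{definition} Let $(u_1,u_2)$ be a pair in $U$. For distinct $x_1,x_2\in U$ and for $B(x,r)\subset U$, define
\[ Q(x_1,x_2)=\prod_{i=1}^2\Big(\frac{s\,u_i(x_i)}{a_i|x_1-x_2|}\Big)^{a_i},\qquad
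M(x,r)=\sup_{\substack{x_1,x_2\in B(x,r)\\ x_1\neq x_2}}Q(x_1,x_2).\]\end{definition}

The constants are chosen so that $M(0,r)=1$ for the pair $(\ell_1^e,\ell_2^e)$. Directly from the definition,
\begin{equation}\label{trivial}
J(x,r)\leq CM(x,r),\qquad |x_1-x_2|\,Q(x_1,x_2)^{1/s}\leq C\max_i u_i(x_i).
\end{equation}

If $c_1,c_2,r>0$, then the functions $c_iu_i(x+r\,\cdot)$ form a pair. At corresponding points and scales, this operation multiplies $Q$, $M$ and $J$ by $r^sc_1^{a_1}c_2^{a_2}$ and leaves $\theta$ unchanged.

For $t>0$, the \emph{truncations} $(u_i-t)^+$ also form a pair. Inside a ball $B\subset U$, the sets $\{u_i\geq t\}$ are compact and disjoint. So the function $Q$ of a truncated pair vanishes near the diagonal, and its extension by zero is upper semicontinuous on $B\times B$. It increases to the original $Q$ as $t\downarrow0$.

Given $X=(x_1,x_2)$ with $x_1\neq x_2$, let $e=(x_1-x_2)/|x_1-x_2|$. Decompose vectors of $\RR^n$ as $\zeta=\zeta'+\zeta_ee$ with $\zeta'\perp e$, and put
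\begin{equation}\label{V} V_\zeta(X)=(\zeta'+a_1\zeta_ee,\ \zeta'-a_2\zeta_ee)\in\RR^{2n}.\end{equation}
For a $C^2$ function $q$ of $X$, let $H_q(X)$ be the symmetric $n\times n$ matrix defined by
\[ H_q\zeta\cdot\zeta=D^2q\,V_\zeta\cdot V_\zeta.\]
Let $\PP(A)=\Lambda\tr A^+-\lambda\tr A^-$ be the maximal Pucci operator. It is monotone and subadditive, and \eqref{Phi} gives $\Phi(A)-\Phi(B)\leq\PP(A-B)$.

The next lemma is the only place in the first part where the structure of the equations is used.

\begin{lemma}\label{key} Let $(u_1,u_2)$ be a pair, let $\kappa\geq0$, and let $q$ be $C^2$. Suppose that
\begin{equation}\label{Psi}
\Psi(x_1,x_2)=\log Q(x_1,x_2)+\kappa\sum_i a_i\sqrt{u_i(x_i)}-q(x_1,x_2)
\end{equation}
has a finite local maximum at $X=(x_1,x_2)$, where $d=|x_1-x_2|>0$. Suppose also that, at this point, $\kappa\sqrt{u_i(x_i)}\leq1$, $d|\nabla q|\leq s/2$ and $d^2|D^2q|\leq1$. Then
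\begin{equation}\label{keyineq}
c\,\kappa\sum_i\sqrt{u_i(x_i)}\leq d^2\,\PP(H_q(X))+Cd\,|\nabla q(X)|.
\end{equation}\end{lemma}

\begin{proof} A dilation of space changes $\Psi$ by a constant, so we may assume $d=1$. Write $\tau=|\nabla q(X)|$ and $w_i=\kappa\sqrt{u_i(x_i)}$. Let
\[ g(t)=\log t+\kappa\sqrt t,\qquad \varphi(y_1,y_2)=s\log|y_1-y_2|+q(y_1,y_2).\]
Then $\sum_i a_ig(u_i(y_i))-\varphi(y_1,y_2)$ has a local maximum at $X$. By upper semicontinuity, this remains true if $u_i$ is replaced by $\max\{u_i,u_i(x_i)/2\}$. So the value $g(0)=-\infty$ causes no difficulty.

Fix $\varepsilon>0$. The theorem on sums \cite[Theorem 3.2]{CIL} provides $(\xi_i,Y_i)$ in the closed second order superjet of $g(u_i)$ at $x_i$ such that
\[ a_1\xi_1=se+\nabla_{x_1}q,\qquad a_2\xi_2=-se+\nabla_{x_2}q,\qquad
\begin{pmatrix}a_1Y_1&0\\0&a_2Y_2\end{pmatrix}\leq D^2\varphi+\varepsilon(D^2\varphi)^2.\]
In particular, $a_i|\xi_i|\geq s/2$. By the chain rule, and by the homogeneity and continuity of $F_i$,
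\begin{equation}\label{jets}
F_i(\xi_i,Y_i+\beta_i\xi_i\otimes\xi_i)\geq0,\qquad
\beta_i=-\frac{g''}{(g')^2}(u_i(x_i))=\frac{1+w_i/4}{(1+w_i/2)^2}.
\end{equation}
Since $0\leq w_i\leq1$, we have $1-\beta_i\geq w_i/3$.

Put $A_i=Y_i+\xi_i\otimes\xi_i$. The Hessian of $\log|z|$ at $e$ is $I-2e\otimes e$. Hence, for $h,k\in\RR^n$,
\begin{equation}\label{forms}\begin{split}
a_1A_1h\cdot h+a_2A_2k\cdot k\leq{}& E(h,k)+D^2q\,(h,k)\cdot(h,k)\\
&+C(\tau+\varepsilon)(|h|^2+|k|^2),
\end{split}\end{equation}
where
\begin{equation}\label{square}\begin{split}
E(h,k)&=s|h'-k'|^2-s(h_e-k_e)^2+\frac{s^2}{a_1}h_e^2+\frac{s^2}{a_2}k_e^2\\
&=s|h'-k'|^2+\frac{s}{a_1a_2}(a_2h_e+a_1k_e)^2.
\end{split}\end{equation}
The second equality uses $s=a_1+a_2$. It shows that $E(V_\zeta)=0$ for every $\zeta$.

Let $R=I-2e\otimes e$ and $T_i=T_i(\xi_i)$. We have $V_\zeta=(T_1(e)\zeta,T_2(e)R\zeta)$ and $|T_i-T_i(e)|\leq C\tau$. Taking $h=T_1\zeta$ and $k=T_2R\zeta$ in \eqref{forms}, we get
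\begin{equation}\label{matrix}
a_1T_1A_1T_1+a_2RT_2A_2T_2R\leq H_q+C(\tau+\varepsilon)I.
\end{equation}
Now set
\[ Z_1=a_1T_1(Y_1+\beta_1\xi_1\otimes\xi_1)T_1,\qquad Z_2=a_2RT_2(Y_2+\beta_2\xi_2\otimes\xi_2)T_2R.\]
By \eqref{jets} and the orthogonal invariance of $\Phi$, we have $\Phi(Z_1)\geq0\geq\Phi(-Z_2)$. Moreover, $Z_1+Z_2$ equals the left side of \eqref{matrix} minus a matrix $N\geq0$ with
\[ \tr N=\sum_i a_i^3(1-\beta_i)|\xi_i|^2\geq c(w_1+w_2).\]
Therefore
\[ 0\leq\Phi(Z_1)-\Phi(-Z_2)\leq\PP(Z_1+Z_2)\leq\PP(H_q)+C(\tau+\varepsilon)-c(w_1+w_2).\]
Let $\varepsilon\to0$.\end{proof}

\begin{proposition}\label{bound} If $(u_1,u_2)$ is a pair in $U$ and $B(x,r)\subset U$, then $M(x,r/2)\leq CJ(x,r)$.\end{proposition}

\begin{proof} There is nothing to prove if $J(x,r)=0$. Otherwise we normalize so that $x=0$, $r=1$ and $S_i(0,1)=1$. It suffices to bound $Q$ on $B_{1/2}\times B_{1/2}$ for the truncated pairs, uniformly in the level of truncation. So assume that the pair is truncated, that $u_i\leq1$ on $B_1$, and that $Q\not\equiv0$ on $B_{1/2}\times B_{1/2}$.

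Let $\eta(y)=1-|y|^2$. Define $\Psi$ by \eqref{Psi} with $\kappa=1$ and $q=-s\log\eta(x_1)$. Then $\exp\Psi$ is upper semicontinuous on $B_1\times B_1$, so it has a positive maximum at some $(x_1,x_2)$. Put
\[ d=|x_1-x_2|,\qquad L=\eta(x_1)Q(x_1,x_2)^{1/s},\qquad \rho=d/\eta(x_1).\]
Since $0\leq\sum a_i\sqrt{u_i}\leq s$, we have $\eta(y_1)Q(y_1,y_2)^{1/s}\leq3L$ on $B_1\times B_1$. Thus we only need to bound $L$.

By \eqref{trivial},
\begin{equation}\label{Lrho} L\rho\leq C\max_iu_i(x_i)\leq C.\end{equation}
Suppose that $L$ is large, so that $\rho$ is small. Then $d<\eta(x_1)/2\leq1-|x_1|$, and both points are interior to $B_1$. Also $d|\nabla q|\leq C\rho$ and $d^2|D^2q|\leq C\rho^2$. So Lemma \ref{key} applies. With the first inequality in \eqref{Lrho}, it gives $\sqrt{L\rho}\leq C\rho$. Hence $L\leq C\rho\leq C/L$, and $L\leq C$.\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}] If $t\leq r/2$, then \eqref{trivial} and Proposition \ref{bound} give
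\[ J(x,t)\leq CM(x,t)\leq CM(x,r/2)\leq CJ(x,r).\]
If $r/2\leq t\leq r$, then $J(x,t)\leq2^sJ(x,r)$.\end{proof}

\begin{remark} In the setting of Example \ref{exP}, let $\mu_i=\Delta_{p_i}u_i$ be the Riesz measures. The main examples are the $p_i$-harmonic measures of two disjoint domains. Caccioppoli's inequality gives $\mu_i(B(x,r))\leq Cr^{n-1}(S_i(x,2r)/r)^{p_i-1}$. So Theorem \ref{growth} implies an estimate of Beurling type:
\[ \prod_{i=1}^2\Big(\frac{\mu_i(B(x,r))}{r^{n-1}}\Big)^{1/\sqrt{p_i-1}}\leq CJ(x,r_0)\quad\text{for }0<r\leq r_0/2.\]\end{remark}

\begin{remark} When $a_1=a_2$, the proof tolerates a bounded right hand side, as in the theorem of Caffarelli, Jerison and Kenig \cite{CJK} for the Laplacian. Suppose only that $F_i\geq-1$ in the definition of a pair. Divide $u_i$ by $1+S_i(0,1)$ and argue as in Proposition \ref{bound}. The lower bound in \eqref{jets} becomes $-d^2g'(u_i)\geq-3d^2/(2u_i)$. This adds $Cd^2(u_1+u_2)/(u_1u_2)\leq C(u_1+u_2)/L^2$ to the right side of \eqref{keyineq}, which the left side absorbs when $L$ is large. We conclude that
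\[ u_1(x_1)u_2(x_2)\leq C(1+S_1(0,1))(1+S_2(0,1))|x_1-x_2|^2\quad\text{for }x_1,x_2\in B_{1/2}.\]\end{remark}

\section{Limits of Pairs and the Case of Equality}\label{SectBlowups}

A bounded family of subsolutions need not be equicontinuous, so we take limits of hypographs. Let $v^j\geq0$ be upper semicontinuous functions on balls that increase to $\RR^n$. We write $v^j\to v$ if, for every $y$,
\begin{enumerate}
\item[(a)] $\limsup v^j(y_j)\leq v(y)$ whenever $y_j\to y$, and
\item[(b)] $v^j(y_j)\to v(y)$ for some sequence $y_j\to y$.
\end{enumerate}
The selection theorem for closed sets, applied to the hypographs, shows that a locally uniformly bounded sequence has a convergent subsequence. The limit is upper semicontinuous.

If the limit $v$ is continuous, then (a) gives $\limsup_j\sup_K(v^j-v)\leq0$ for compact $K$. Using (b) at interior points of $B_1$, we then get
\begin{equation}\label{hypconv}
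\HD[\hyp v^j,\hyp v]\to0,\qquad \max_{B_1}v^j\to\max_{B_1}v.
\end{equation}

\begin{lemma}\label{limit} Let $(u_1^j,u_2^j)$ be locally uniformly bounded pairs with $Q^j\leq1$, and suppose that $u_i^j\to u_i$. Then $(u_1,u_2)$ is a pair in $\RR^n$ with $Q\leq1$.\end{lemma}

\begin{proof} The inequality $\prod_i(su_i^j(x_i)/a_i)^{a_i}\leq|x_1-x_2|^s$ holds for all $x_1,x_2$, including $x_1=x_2$. By (b), it passes to the limit. This gives $Q\leq1$ and $u_1u_2=0$.

Suppose that $\varphi$ touches $u_i$ from above at $y$, where $u_i(y)>0$ and $\nabla\varphi(y)\neq0$. By (a) and (b), the function $u_i^j-\varphi-|\cdot-y|^4$ has local maxima at points $y_j\to y$ with $u_i^j(y_j)\to u_i(y)$. The subsolution inequality at $y_j$ passes to the limit, because $F_i$ is continuous where $\xi\neq0$.\end{proof}

To identify the extremal pairs, we use a theorem of Bony \cite[Th\'eor\`eme 2.1]{Bo}. Let $K$ be relatively closed in an open set $\mathcal O\subset\RR^m$, and let $V$ be a locally Lipschitz vector field on $\mathcal O$. Suppose that $V(Z)\cdot(Z-Z_0)=0$ whenever a closed ball in $\mathcal O$ with center $Z_0$ meets $K$ exactly in one boundary point $Z$. Then every integral curve of $V$ that meets $K$ is contained in $K$.

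\begin{proposition}\label{rigid} Let $(u_1,u_2)$ be a pair in $\RR^n$ with $Q\leq1$, and suppose that $Q=1$ at some point. Then there are $z\in\RR^n$, a unit vector $e$, and $c_1,c_2>0$ with $c_1^{a_1}c_2^{a_2}=1$, such that $u_i=c_i\ell_i^e(\cdot-z)$ for $i=1,2$.\end{proposition}

\begin{proof} Let $\mathcal O\subset\RR^{2n}$ be the complement of the diagonal. The set $K=\{Q=1\}$ is relatively closed in $\mathcal O$, by upper semicontinuity. We first check Bony's condition for the smooth vector fields $V_\zeta$ in \eqref{V}.

Let $\mathcal B\subset\mathcal O$ be a closed ball with center $Z_0$ and radius $\rho$ that meets $K$ only at $Z\in\partial\mathcal B$. Define $\nu(X)\in\RR^n$ by $\nu(X)\cdot\zeta=(X-Z_0)\cdot V_\zeta(X)$. Suppose that $\nu(Z)\neq0$. Choose a closed ball $\mathcal N\subset\mathcal O$ centered at $Z$ on which $\nu$ does not vanish. In this paragraph and the next, constants may depend on $\mathcal B$ and $\mathcal N$. For $k,\varepsilon>0$, put
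\[ b(X)=\exp(-k|X-Z_0|^2),\qquad q=\varepsilon\big(\exp(-k\rho^2)-b\big).\]
On $\mathcal N$ we have $|\nabla q|\leq C\varepsilon kb$ and $H_q\leq\varepsilon b(-4k^2\nu\otimes\nu+CkI)$. Hence the right side of \eqref{keyineq} is at most $\varepsilon b(-ck^2+Ck)$. Fix $k$ so large that this is negative.

The function $\Psi=\log Q-q$ vanishes at $Z$. It is negative on $\partial\mathcal N\setminus\mathcal B$, where $q>0$. On the compact set $\partial\mathcal N\cap\mathcal B$, the maximum of $Q$ is less than 1, so $\Psi$ is negative there too if $\varepsilon$ is small. Thus $\Psi$ has a finite maximum in the interior of $\mathcal N$. For small $\varepsilon$, this contradicts Lemma \ref{key} with $\kappa=0$. So $\nu(Z)=0$, and $K$ is invariant under the flow of every $V_\zeta$.

Choose coordinates in which some point of $K$ has the form $((0,a_1t_0),(0,-a_2t_0))$ with $t_0>0$. The vector $e$ is constant along the flows, so
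\[ \big((y',a_1t),\ (y',-a_2t)\big)\in K\quad\text{for all }y'\in\RR^{n-1}\text{ and }t>0.\]
In particular, $u_1>0$ in the open upper half-space and $u_2>0$ in the open lower half-space. Let $y=(y',a_1t)$ and $y^*=(y',-a_2t)$. For $x$ near $y$, the inequality $Q(x,y^*)\leq Q(y,y^*)$ reads
\[ \log\frac{u_1(x)}{u_1(y)}\leq\frac{s}{a_1}\log\frac{|x-y^*|}{|y-y^*|}=\frac{x_n-y_n}{y_n}+O(|x-y|^2).\]
The error is locally uniform in the upper half-space. So $f(x)=\log(u_1(x)/x_n)$ satisfies $f(x)-f(y)\leq O(|x-y|^2)$. Exchanging $x$ and $y$, we see that $f$ is constant.

Thus $u_1=c_1x_n$ for $x_n>0$. The equality $Q(y,y^*)=1$ now gives $u_2=c_2|x_n|$ for $x_n<0$, with $c_1^{a_1}c_2^{a_2}=1$. Each function vanishes in the opposite open half-space, since $u_1u_2=0$. Finally, if $x_n=0$, then $Q(x,x-te_n)\leq1$ gives $u_1(x)=O(t)$ as $t\downarrow0$. So $u_1(x)=0$, and likewise $u_2(x)=0$.\end{proof}

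\section{Local Flatness of Pairs}\label{SectFlat}

The supremum that defines $M$ might be approached only near the diagonal, where Proposition \ref{rigid} says nothing. A second use of Lemma \ref{key} excludes this when $M$ is nearly constant over a range of scales.

\begin{lemma}\label{separate} There are $\delta_0,\rho_0>0$, depending only on $n,\lambda,\Lambda,a_1,a_2$, with the following property. Let $0<\delta\leq\delta_0$, and let $(u_1,u_2)$ be a pair near $B_1$ with $M(0,1)\leq1$ and $M(0,\delta)>1-\delta$. Then there are $x_1,x_2\in B_1$ with $|x_1-x_2|\geq\rho_0$ and $Q(x_1,x_2)\geq1-C\delta$.\end{lemma}

\begin{proof} Multiplying the $u_i$ by constants, we can arrange that $S_1(0,1)=S_2(0,1)$ without changing $Q$. By \eqref{trivial}, we then have $u_i\leq C_0$ on $B_1$. Choose $y_1,y_2\in B_\delta$ with $Q(y_1,y_2)>1-\delta$. Truncate the pair at a level so low that this inequality persists. Truncation decreases $Q$, so it suffices to find $x_1,x_2$ for the truncated pair.

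Let $A=s\sqrt{C_0}+1$. Define $\Psi$ by \eqref{Psi} with
\[ \kappa=4\delta,\qquad q=\kappa A(|x_1|^2+|x_2|^2).\]
On the boundary of $B_1\times B_1$, we have $\Psi\leq\kappa s\sqrt{C_0}-\kappa A=-\kappa$. If $\delta_0$ is small, then
\[ \Psi(y_1,y_2)\geq\log(1-\delta)-2\kappa A\delta^2>-\kappa.\]
So $\Psi$ has an interior maximum at some $(x_1,x_2)$, and there $\log Q\geq-\kappa A$. In particular, $Q(x_1,x_2)\geq1-C\delta\geq1/2$.

Let $d=|x_1-x_2|\leq2$. By \eqref{trivial}, $\max_iu_i(x_i)\geq cd$. The hypotheses of Lemma \ref{key} hold when $\delta_0$ is small, and \eqref{keyineq} gives $c\kappa\sqrt d\leq C\kappa d$. This bounds $d$ from below, independently of $\delta$.\end{proof}

We can now prove the uniform alternative. It plays the part of \cite[Theorem 1.4]{B}, and the proof by normal families is modeled on the one given there.

\begin{proposition}\label{gap} For every $\varepsilon>0$ there is $\delta\in(0,1/2)$, depending only on $\varepsilon,n,\lambda,\Lambda,a_1,a_2$, with the following property. If $(u_1,u_2)$ is a pair in $U$ and $B(x,r/\delta)\subset U$, then at least one of these statements holds:
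\begin{enumerate}
\item[(i)] $M(x,\delta r)\leq(1-\delta)M(x,r/\delta)$;
\item[(ii)] $\theta(x,r)<\varepsilon$ and $|J(x,r)-M(x,r/\delta)|<\varepsilon M(x,r/\delta)$.
\end{enumerate}\end{proposition}

\begin{proof} Suppose that, for each large $j$, both statements fail for some pair with $\delta=1/j$. Since (i) fails, $M(x,r/\delta)$ is positive and finite. After normalizing, we have pairs $(u_1^j,u_2^j)$ with
\[ M^j(0,j)=1,\qquad M^j(0,1/j)>1-1/j,\]
for which (ii) fails at $x=0$ and $r=1$.

By Lemma \ref{separate}, there are $x_1^j,x_2^j\in B_1$ with $|x_1^j-x_2^j|\geq\rho_0$ and $Q^j(x_1^j,x_2^j)\to1$. Without changing $Q^j$, multiply the two functions by constants so that
\[ \frac{s\,u_i^j(x_i^j)}{a_i|x_1^j-x_2^j|}=Q^j(x_1^j,x_2^j)^{1/s}\quad\text{for }i=1,2.\]
Then $u_i^j(x_i^j)\geq c$. The inequality $Q^j(y,x_2^j)\leq1$ gives $u_1^j(y)\leq C(1+|y|)^{s/a_1}$ on $B_j$, and there is a similar bound for $u_2^j$.

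Pass to a subsequence along which $u_i^j\to u_i$ and $x_i^j\to x_i$. By Lemma \ref{limit}, the limit is a pair with $Q\leq1$. By (a), $Q(x_1,x_2)=1$. Proposition \ref{rigid} shows that $u_i=c_i\ell_i^e(\cdot-z)$ with $c_1^{a_1}c_2^{a_2}=1$.

We claim that $z\cdot e=0$. Otherwise one of the $u_i$ vanishes on some ball $B_t$, and (a) gives $J^j(0,t)\to0$. Then $M^j(0,t/2)\to0$ by Proposition \ref{bound}, which contradicts $M^j(0,1/j)\to1$.

So $u_i=c_i\ell_i^e$. By \eqref{hypconv}, $S_i^j(0,1)\to c_i$, $J^j(0,1)\to1$ and $\theta^j(0,1)\to0$. Thus (ii) holds for large $j$, a contradiction.\end{proof}

Write $M(x,0)=\lim_{r\to0}M(x,r)$. The limit exists by monotonicity, and it is finite by Proposition \ref{bound}. A single comparison now controls all smaller scales.

\begin{corollary}\label{allscales} Let $\varepsilon$ and $\delta$ be as in Proposition \ref{gap}. If $M(x,0)>(1-\delta)M(x,r_0)$, then {\rm(ii)} holds for every $0<r\leq\delta r_0$.\end{corollary}

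\begin{proof} For such $r$, we have $M(x,\delta r)\geq M(x,0)>(1-\delta)M(x,r/\delta)$. So (i) fails.\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}] If $M(x,0)=0$, then $J(x,r)\to0$ by \eqref{trivial}. If $M(x,0)>0$, then for every $\varepsilon$ the hypothesis of Corollary \ref{allscales} holds with some $r_0$. Hence $J(x,r)\to M(x,0)$ and $\theta(x,r)\to0$. In both cases, $J(x,0)=M(x,0)$. This function is upper semicontinuous, because $M(y,0)\leq M(x,r)$ when $|y-x|<r$. We have proved (1) and (2).

For (3) we use a covering argument of the kind found in \cite{MV}. Fix $\tau\in(0,1/2)$. Let $\varepsilon\in(0,1)$ be small, depending on $\tau$, and take $\delta$ from Proposition \ref{gap}. The set $\Gamma$ is the union, over positive rational $t$ and $r_0$, of the sets
\[ G=\{x: B(x,r_0)\subset U,\ \ (1-\delta)M(x,r_0)<t<M(x,0)\}.\]
Let $x\in G$ and $r\leq\delta r_0$. By Corollary \ref{allscales}, $J(x,r)\leq4t$, and there is a unit vector $e$ such that
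\[ u_i(x+ry)\leq S_i(x,r)(\ell_i^e(y)+2\varepsilon)\quad\text{for }y\in B_1,\ i=1,2.\]
Suppose that $z\in B(x,r/2)$ and $|(z-x)\cdot e|\geq\tau r$. Then $u_i\leq2\varepsilon S_i(x,r)$ on $B(z,\tau r)$ for one of the two indices. By Proposition \ref{bound},
\[ M(z,0)\leq CJ(z,\tau r)\leq C\varepsilon^{\min\{a_1,a_2\}}\tau^{-s}t<t,\]
provided that $\varepsilon$ was chosen small enough. So $z\notin G$.

Thus $G\cap B(x,r/2)$ lies within distance $\tau r$ of a hyperplane. It can therefore be covered by $C_n\tau^{1-n}$ balls of radius $\tau r/2$ centered on $G$. Iterating, we obtain
\[ \dim_HG\leq n-1+\frac{\log C_n}{\log(1/\tau)}.\]
The same bound holds for the countable union $\Gamma$. Let $\tau\to0$.\end{proof}

\begin{proof}[Proof of Corollary \ref{FHcor}] By homogeneity, $J(0,r)=J(0,1)r^{\sum a_i(\alpha_i-1)}$, and $J(0,1)>0$. So the inequality follows from Theorem \ref{growth}. In the case of equality, $J(0,0)>0$, and hence $\theta(0,r)\to0$. But $\theta(0,r)$ does not depend on $r$, so it is zero.\end{proof}

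\section{Lipschitz Regularity in Nonlinear Free Boundary Problems}\label{SectFB}

In a two-phase problem, the free boundary condition prevents one slope from being large unless the other is large too. Theorem \ref{growth} prevents both from being large at once. We now make this precise for viscosity solutions and for minimizers.

\subsection{Definitions and Conventions}

Let $u$ be continuous near $B_1$, and put $u_1=u^+$ and $u_2=u^-$. We say that $u$ \emph{solves the equations in its phases} in either of the following settings.
\begin{enumerate}
\item[(P)] The operators are those of Example \ref{exP}, and $u_i$ is $p_i$-harmonic in $\{u_i>0\}$.
\item[(F)] The operators are those of Example \ref{exF}, and $\Phi(D^2u)=0$ in $\{u\neq0\}$.
\end{enumerate}
In both settings, $(u_1,u_2)$ is a pair. In $\{u_i>0\}$, the function $u_i$ is a viscosity solution of $F_i=0$, and it satisfies the scale invariant Harnack inequality and interior gradient estimate. See \cite{HKM,JLM,DiB} for (P) and \cite{CC} for (F).

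A \emph{barrier at $z$} is a smooth function $\psi$ near $z$ such that $\psi(z)=0$, $|\nabla\psi(z)|=1$ and
\begin{equation}\label{barrier}
F_i(\nabla\psi,D^2\psi)>0>F_i(-\nabla\psi,-D^2\psi)\quad\text{for }i=1,2.
\end{equation}

\begin{definition}\label{balanced} Let $G:[0,\infty)\to[0,\infty)$ be nondecreasing. We say that $u$ is \emph{$G$-balanced} if the following holds. Whenever $u(z)=0$, $\psi$ is a barrier at $z$, $\alpha,\beta>0$, and either $u$ or $-u$ is at least $\alpha\psi^+-\beta\psi^-$ near $z$, we have $\alpha\leq G(\beta)$.\end{definition}

This is weaker than the usual viscosity formulation of a condition $u_\nu^+=G_0(u_\nu^-,x,\nu)$ on $\partial\{u>0\}\cup\partial\{u<0\}$. Indeed, suppose that $g_1(t)\leq G_0(t,x,\nu)\leq g_2(t)$, where $g_1,g_2$ are nondecreasing and $g_1(t)\to\infty$ as $t\to\infty$. Then a viscosity solution is $G$-balanced for any nondecreasing $G\geq g_2$ such that $G(\beta)\geq t$ whenever $g_1(t)\leq\beta$. No smoothness or asymptotic linearity of $G_0$ is needed.

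For the variational problem, fix $p_1,\dots,p_N\in(1,\infty)$ and $\lambda_1,\dots,\lambda_N\geq0$. Call $(u_1,\dots,u_N)$ \emph{admissible} in $U$ if $0\leq u_i\in W^{1,p_i}_{\mathrm{loc}}(U)$ and $u_iu_j=0$ almost everywhere for $i\neq j$. A \emph{local minimizer} is an admissible family that minimizes
\begin{equation}\label{energy} \sum_{i=1}^N\int_B\big(|\nabla u_i|^{p_i}+\lambda_i\chi_{\{u_i>0\}}\big),\end{equation}
for every ball $B\subset U$, among the admissible families that agree with it outside $B$. The functional \eqref{pq} is the case $N=2$, $\lambda_1=\lambda_2=0$.

\subsection{Regularity Theorems}

\begin{theorem}\label{viscthm} Suppose that $u$ solves the equations in its phases, in setting {\rm(P)} or {\rm(F)}, and is $G$-balanced. Then $u$ is Lipschitz in $B_{1/2}$. The Lipschitz constant depends only on $n,\lambda,\Lambda,a_1,a_2$, $G$ and $\max_{B_1}|u|$.\end{theorem}

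\begin{theorem}\label{minthm} Every component of a local minimizer of \eqref{energy} is locally Lipschitz. In particular, local minimizers of \eqref{pq} are locally Lipschitz for all $p,q\in(1,\infty)$ and all $n\geq2$.\end{theorem}

Two-plane solutions with unequal slopes show that one cannot expect continuity of the gradient. Before giving the proofs, we mention three questions that our method leaves open.

\begin{problem} Is the set $\Gamma$ in Theorem \ref{structure} countably $(n-1)$-rectifiable? For the Laplacian, this is a theorem of Allen, Kriventsov and Neumayer \cite{AKN}.\end{problem}

\begin{problem} Does Theorem \ref{viscthm} hold for homogeneous operators $\Phi$ that are not orthogonally invariant? We used the invariance to remove the reflection $R$ in Lemma \ref{key}.\end{problem}

\begin{problem} Our monotone quantity is a supremum. Is there a monotone integral quantity for the $p$-Laplacian that reduces to the one in \cite{ACF} when $p=2$?\end{problem}

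\subsection{Proof of Theorem \ref{viscthm}}

With Theorem \ref{growth} available, we can follow the barrier argument of Caffarelli \cite{Caf}. Let $K=\max_{B_1}|u|$. Since $u$ is continuous, it suffices to bound $|\nabla u(x_0)|$ at points $x_0\in B_{1/2}$ where $u(x_0)\neq0$. The two phases play symmetric roles, so assume that $u(x_0)>0$. Let $d=\dist(x_0,\{u\leq0\})$. If $d\geq1/4$, the interior gradient estimate suffices.

Suppose that $d<1/4$, and choose $z\in\partial B(x_0,d)$ with $u(z)=0$. Put
\[ \sigma_1=u(x_0)/d,\qquad \sigma_2=S_2(x_0,2d)/d.\]
By Harnack's inequality and the gradient estimate, $|\nabla u(x_0)|\leq C\sigma_1$ and $u\geq c\sigma_1d$ on $B(x_0,d/2)$. By Theorem \ref{growth},
\begin{equation}\label{product}
\sigma_1^{a_1}\sigma_2^{a_2}\leq CJ(x_0,2d)\leq CJ(x_0,1/2)\leq CK^s.
\end{equation}

Let
\[ \psi(x)=\frac dk\Big(\frac{d^k}{|x-x_0|^k}-1\Big).\]
Up to a positive factor, the matrix $T_i(\nabla\psi)D^2\psi\,T_i(\nabla\psi)$ has the eigenvalue $a_i^2(k+1)$ once and the eigenvalue $-1$ with multiplicity $n-1$. Fix $k\geq1$ so that $\lambda a_i^2(k+1)>\Lambda(n-1)$ for both $i$. Then \eqref{barrier} holds away from $x_0$, and $\psi$ is a barrier at $z$.

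Take $\alpha=c_1\sigma_1$ and $\beta=C_1(1+\sigma_2)$, with $c_1$ small and $C_1$ large. We claim that
\[ u_1\geq\alpha\psi\ \text{ on }\{d/2\leq|x-x_0|\leq d\},\qquad
u_2\leq-\beta\psi\ \text{ on }\{d\leq|x-x_0|\leq2d\}.\]
Each inequality holds on the boundary of its annulus. A negative interior minimum of $u_1-\alpha\psi$, or a positive interior maximum of $u_2+\beta\psi$, would occur where the corresponding $u_i$ is positive. That would contradict \eqref{barrier}. This proves the claim.

It follows that $u\geq\alpha\psi^+-\beta\psi^-$ near $z$, and so $c_1\sigma_1\leq G(C_1(1+\sigma_2))$. This bounds $\sigma_1$ if $\sigma_2\leq1$. If $\sigma_2>1$, then \eqref{product} bounds $\sigma_1$. \qed

\subsection{Proof of Theorem \ref{minthm}}

We will show that each component $v=u_i$, with $p=p_i$, satisfies
\begin{equation}\label{almost}
\int_{B(x,r)}|\nabla v|^p\leq\int_{B(x,r)}|\nabla h|^p+Kr^n
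\end{equation}
on small balls, where $h$ is the $p$-harmonic function in $B(x,r)$ with the same boundary values as $v$. After that, the phases can be treated separately, by arguments familiar from one-phase problems.

\begin{lemma}\label{onephase} Let $v\geq0$ be a bounded weak subsolution of the $p$-Laplace equation near $B_1$ that satisfies \eqref{almost} for all $B(x,r)\subset B_1$. Then $v$ is continuous in $B_{1/2}$, and there is $L<\infty$ such that $\max_{B(z,r)}v\leq Lr$ whenever $z\in B_{1/4}$, $v(z)=0$ and $r\leq1/4$.\end{lemma}

\begin{proof} Here constants depend on $n$ and $p$. The convexity of $|\xi|^p$ and the equation for $h$ give
\[ \int_{B(x,r)}(|\nabla v|+|\nabla h|)^{p-2}|\nabla v-\nabla h|^2\leq C\int_{B(x,r)}(|\nabla v|^p-|\nabla h|^p)\leq CKr^n.\]
Using Young's inequality if $p<2$, we deduce that, for every $\delta>0$,
\begin{equation}\label{compare}
\int_{B(x,r)}|\nabla v-\nabla h|^p\leq\delta\int_{B(x,r)}|\nabla v|^p+C_\delta Kr^n.
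\end{equation}
Let $\omega(r)=r^{-n}\int_{B(x,r)}|\nabla v|^p$. The interior gradient estimate gives $|\nabla h|^p\leq C\omega(r)$ on $B(x,r/2)$. For $\tau<1/2$, take $\delta=\tau^n$ in \eqref{compare}. We obtain
\[ \omega(\tau r)\leq C_0\,\omega(r)+C_\tau K,\]
with $C_0$ independent of $\tau$. Choose $\tau$ so that $2C_0\leq\tau^{-p/2}$, and iterate. This gives $\omega(r)\leq Cr^{-p/2}(\omega(1/4)+K)$ for $x\in B_{5/8}$ and $r\leq1/4$. By Morrey's lemma and Caccioppoli's inequality,
\begin{equation}\label{holder} \|v\|_{C^{1/2}(B_{1/2})}\leq C\Big(\sup_{B_1}v+K^{1/p}\Big).\end{equation}

Suppose that no $L$ exists. Then there are zeros $z_j\in B_{1/4}$ and radii $r_j\leq1/4$ such that $m_j=\max_{B(z_j,r_j)}v$ satisfies $m_j/r_j\to\infty$. Increasing $r_j$ if necessary, we may assume that it maximizes $r^{-1}\max_{B(z_j,r)}v$ over $r\in[r_j,1/4]$. Since $v$ is bounded, $r_j\to0$.

For large $j$, the functions $v_j=v(z_j+r_j\,\cdot)/m_j$ are at most 4 on $B_4$. They satisfy \eqref{almost} there with the constants $K(r_j/m_j)^p\to0$. By \eqref{holder}, a subsequence converges uniformly on $B_2$ to a function $v_\infty\geq0$ with $v_\infty(0)=0$ and $\max_{B_1}v_\infty=1$.

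Let $h_j$ be the $p$-harmonic replacement of $v_j$ in $B_2$. By \eqref{compare} and the inequalities of Caccioppoli and Poincar\'e, $v_j-h_j\to0$ in $L^p(B_2)$. The $h_j$ are uniformly bounded, so $v_\infty$ is $p$-harmonic in the interior of $B_2$. This contradicts Harnack's inequality.\end{proof}

Now let $(u_1,\dots,u_N)$ be a local minimizer. Let $\varphi\geq0$ be smooth and supported in a small ball, and let $t>0$. Replacing $u_i$ by $(u_i-t\varphi)^+$ preserves admissibility and does not enlarge $\{u_i>0\}$. Hence $\int|\nabla u_i|^{p_i}\leq\int|\nabla(u_i-t\varphi)|^{p_i}$ on that ball. Letting $t\to0$, we see that $u_i$ is a weak subsolution of the $p_i$-Laplace equation.

So $u_i$ is locally bounded, and its essential upper limit is a $p_i$-subharmonic representative \cite{HKM}. We use this representative. If $u_i(x)>0$, the weak Harnack inequality applied to $S_i(x,r)-u_i$ shows that $\{u_i>0\}$ has density one at $x$. Therefore $u_iu_j=0$ everywhere for $i\neq j$, and any two components form a pair as in Example \ref{exP}.

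The conclusion is local, so we restrict $x$ to a compact subset of $U$ and $r$ to a small interval $(0,r_0]$. From now on, constants may depend on the minimizer and on this compact set. By Theorem \ref{growth},
\[ \Big(\frac{S_i(x,4r)}{r}\Big)^{\sqrt{p_i-1}}\Big(\frac{S_j(x,4r)}{r}\Big)^{\sqrt{p_j-1}}\leq C\quad\text{for }i\neq j.\]
So there is a constant $K_0$ such that, for each $x$ and $r$, at most one index satisfies $S_i(x,4r)>K_0r$.

Fix $i$. If $S_i(x,4r)\leq K_0r$, then Caccioppoli's inequality gives $\int_{B(x,r)}|\nabla u_i|^{p_i}\leq Cr^n$, which implies \eqref{almost}. Otherwise, $S_j(x,4r)\leq K_0r$ for every $j\neq i$. Take a cutoff $0\leq\eta\leq1$ with $\eta=0$ on $B(x,r)$, $\eta=1$ outside $B(x,2r)$ and $|\nabla\eta|\leq2/r$. Replace $u_i$ by its $p_i$-harmonic replacement $h\geq0$ in $B(x,r)$, and replace every other $u_j$ by $\eta u_j$. The new family is admissible. By Caccioppoli's inequality,
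\[ \int_{B(x,2r)}|\nabla(\eta u_j)|^{p_j}\leq Cr^n\quad\text{for }j\neq i.\]
The volume terms in \eqref{energy} on $B(x,2r)$ are also at most $Cr^n$. So minimality gives \eqref{almost} in this case too.

By Lemma \ref{onephase}, rescaled to small balls, each $u_i$ is continuous and grows at most linearly away from its zeros, locally uniformly. In the open set $\{u_i>0\}$ the other components vanish, so $u_i$ is $p_i$-harmonic there by minimality. The interior gradient estimate now bounds $|\nabla u_i|$ on the intersection of $\{u_i>0\}$ with any compact subset of $U$. Hence $u_i$ is locally Lipschitz. \qed

\end{document}
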